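# Forced oscillations of an inviscid gas in a closed tube, for pistons and forces of any size

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the one-dimensional isentropic Euler equations between two periodically moving pistons, with a bounded periodic force, have a time-periodic entropy solution of any prescribed mass. This holds for every γ > 1, with no smallness, non-resonance or damping assumption. The solution is joined to the state of rest by a connected set of periodic solutions. The proof combines continuation under vanishing friction with a new amplitude bound, which holds for all bounded entropy solutions and is independent of the initial data.

## 1. Introduction

Consider a gas in a tube $a(t)<x<b(t)$ with impermeable ends:

$$\rho_t+(\rho u)_x=0,\qquad (\rho u)_t+(\rho u^2+p)_x=\rho f,\qquad p=\kappa\rho^\gamma,\quad \gamma>1. \tag{1}$$

Put $\theta=(\gamma-1)/2$. We choose the unit of density so that $\kappa=\theta^2/\gamma$.

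If $a,b,f$ are $T$-periodic in time, is there a $T$-periodic flow? The linearized problem has none at resonance. The asymptotic theory of Chester [4] predicts periodic flows in which shocks dissipate the energy supplied. An existence proof must show that shocks do this at every amplitude.

### Previous results

Periodic solutions are known for viscous gases (Matsumura–Nishida [13]) and for scalar conservation laws (Takeno [16]). For inviscid systems they are known for supersonic through-flow (Yuan [20], Tsuge [17]) and for small smooth flows with dissipative boundary conditions (Qu [15]).

For a closed tube, the best result I know is due to Tsuge [18]. It treats fixed walls, $1<\gamma\le5/3$, and a sufficiently small force. I know of no existence theorem for large forces, or for a piston that changes the length of the tube.

For unforced flow, Glimm and Lax [8] proved decay for data of small oscillation. Chen and Frid [3] proved that large space-periodic solutions decay in $L^1$, without a rate. Tsuge [19] and Lu, Sawada and Tsuge [12] constructed large solutions that approach an attracting region. In [12], which treats the closed tube for $\gamma\le5/3$, the size of the region depends on the initial energy and the entry time depends on the initial amplitude.

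### New results

Entropy solutions are defined in Section 2. They are bounded and may contain vacuum.

**Theorem 1.** *Let $\gamma>1$, $T>0$ and $M>0$. Let $a<b$ be $T$-periodic $C^2$ functions, and let $f\in L^\infty(\mathbb R^2)$ be $T$-periodic in $t$. Then (1) has a $T$-periodic entropy solution of mass $M$ in the tube.*

*More precisely, for $0\le\lambda\le1$ consider the data*

$$a_\lambda=(1-\lambda)a(0)+\lambda a,\qquad b_\lambda=(1-\lambda)b(0)+\lambda b,\qquad f_\lambda=\lambda f .$$

*There is a compact connected subset of $[0,1]\times L^1((0,T)\times\mathbb R)^2$ that contains the state of rest at $\lambda=0$ and meets $\lambda=1$. Its points are pairs $(\lambda,(\rho,\rho u))$, where $(\rho,u)$ is a $T$-periodic entropy solution of mass $M$ for these data, extended by zero outside the tube.*

The main estimate is stated on the circle $\mathbb T=\mathbb R/\mathbb Z$.

**Theorem 2.** *For each $\gamma>1$ there is $C_\gamma\ge1$ with the following property. Let $(\rho,u)$ be any entropy solution on $(0,\infty)\times\mathbb T$ with mass $M$, zero total momentum, and force $S$ satisfying $|S|\le A+B|u|$ for constants $A,B\ge0$. Then*

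$$|u|+\rho^\theta\le C_\gamma\Big(M^\theta+\sqrt A+B+\frac1t\Big)\quad\text{a.e.}$$

Lemma 4 below converts this into a statement about tubes.

**Corollary 3.** *Every entropy solution of mass $M$ in a fixed tube of length $\ell$, defined for $t>0$, satisfies*

$$|u|+\rho^\theta\le C(\gamma)\Big((M/\ell)^\theta+\sqrt{\ell\|f\|_\infty}+\ell/t\Big)\quad\text{a.e.}$$

No uniqueness or stability of the periodic solution is claimed.

### Method

The existence proof follows the scheme of Benevieri, Calamai, Furi and Pera [2] for forced motion on a compact manifold. They add friction to make a compact set of states invariant. They compute the fixed point index of the period map on a space of maps into that set, and show that the resulting connected branch survives as the friction vanishes. Their limiting branch may escape to infinite amplitude at a bounded value of the parameter.

Here viscosity, together with a cutoff, plays the role of friction, and Theorem 2 rules out the escape.

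Theorem 2 has two steps. After rescaling, a flow of large amplitude has small mass. To keep its energy, it must repeatedly concentrate. Concentration forces the gas through many intermediate densities, and an interaction estimate shows that this cannot happen often (Section 4). A loss of energy then forces a loss of amplitude (Section 5).

We use the kinetic entropies of Lions, Perthame and Tadmor [11], Varadhan's interaction identity (see [9]), and Gehring's covering argument [7]. Section 5 adapts Tsuge's nonlocal correction of the Riemann invariants [12, 18, 19] to arbitrary entropy solutions, using exponential entropies in the manner of Lax.

## 2. Entropy solutions

Write $m=\rho u$ and $r=\rho^\theta$, and set $u=0$ where $\rho=0$. Let $\mathsf E$ denote expectation in a variable $s\in(-1,1)$ with density proportional to $(1-s^2)^{(1-\theta)/(2\theta)}$. Then

$$\mathsf Es=0,\qquad \sigma:=\mathsf Es^2=\theta/\gamma<1/2,\qquad p=\theta\sigma\rho r^2 .$$

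Put $\xi=u+rs$ and $v=u+\theta rs$. By [11], every smooth $\psi$ gives an entropy pair

$$\eta_\psi=\rho\,\mathsf E\psi(\xi),\qquad q_\psi=\rho\,\mathsf E[v\psi(\xi)].$$

The choices $\psi=1$ and $\psi=\xi$ give $(\rho,m)$ and $(m,\rho u^2+p)$. Twice the energy density is

$$e:=\eta_{\xi^2}=\rho(u^2+\sigma r^2).$$

**On the circle.** A bounded measurable pair $(\rho,u)$ with $\rho\ge0$ is an *entropy solution with bounded force $S$* if

$$\partial_t\eta_\psi+\partial_xq_\psi\le S\eta_{\psi'} \tag{2}$$

in distributions, for every smooth convex $\psi$. Affine $\psi$ give (1) with $f=S$.

An equivalent condition is

$$\iint\rho\,\mathsf E\big[(\Phi_t+v\Phi_x+S\Phi_\xi)(t,x,\xi)\big]\,dx\,dt\ge0 \tag{3}$$

for all $C^1$ functions $\Phi$ that are convex in $\xi$ and compactly supported in time. Indeed, (2) is the case $\Phi=\varphi(t,x)\psi(\xi)$ with $\varphi\ge0$, and a mollification of a general $\Phi$ is a superposition of such products. The same argument allows continuous, piecewise $C^1$ functions whose derivatives jump at finitely many values of $x$.

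**In the tube.** We require (3), with $S=f$ and integration over the tube, for all $\Phi$ as above that are $C^1$ up to the walls and *specular*. This means that $\Phi(t,a(t),\dot a(t)+\cdot)$ and $\Phi(t,b(t),\dot b(t)+\cdot)$ are even functions.

This definition includes (1) and (2) in the interior. Taking $\Phi=\pm\varphi(t,x)$ gives the weak form of impermeability of the walls.

**Lemma 4.** *Put $L=2(b-a)$ and*

$$x=a+Ly,\qquad \tilde t=\int_0^tL^{-1-\theta},\qquad \tilde\rho=L\rho,\qquad \tilde u=L^\theta(u-\dot a-\dot Ly),$$

$$g=L^\gamma(f-\ddot a-\ddot Ly),\qquad \beta=(1-\theta)L^\theta\dot L .$$

*Extend $\tilde\rho$ evenly, and $\tilde u$ and $g$ oddly, from $0<y<1/2$ to $\mathbb T$. Then $(\rho,u)$ is an entropy solution of mass $M$ in the tube if and only if $(\tilde\rho,\tilde u)$ is an entropy solution of mass $2M$ on the circle with force $S=g-\beta\tilde u$.*

*Proof.* Set $\tilde\Phi(\tilde t,y,\tilde\xi)=\Phi(t,a+Ly,\dot a+\dot Ly+L^{-\theta}\tilde\xi)$. Since $\tilde v-\theta\tilde\xi=(1-\theta)\tilde u$, the chain rule gives

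$$L^{1+\theta}(\Phi_t+v\Phi_x+f\Phi_\xi)=\tilde\Phi_{\tilde t}+\tilde v\,\tilde\Phi_y+(g-\beta\tilde u)\tilde\Phi_{\tilde\xi}.$$

Also $\rho\,dx\,dt=L^{1+\theta}\tilde\rho\,dy\,d\tilde t$, and convexity is preserved.

By symmetry, it suffices on the circle to use test functions invariant under $(y,\tilde\xi)\mapsto(-y,-\tilde\xi)$. Their restrictions to $[0,1/2]$ are specular. Conversely, each specular test function has an invariant extension that is continuous and piecewise $C^1$. In both directions, the integral over the circle is twice the integral over $(0,1/2)$. ∎

The reflected solution has zero total momentum, so Theorem 2 applies to it. For constant $a,b$ this gives Corollary 3.

## 3. The interaction estimate

In Sections 3–6, the constants $c,C>0$ depend only on $\gamma$. A bar denotes integration over $x\in\mathbb T$. Let $G$ be the periodic function equal to $\frac12-x$ on $(0,1)$. Then $|G|\le\frac12$ and $\partial_x(G*\varphi)=\varphi-\bar\varphi$.

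**Lemma 5.** *Let $I$ be a bounded open interval. For $i=1,2$, let $\eta_i,q_i\in L^\infty(I\times\mathbb T)$ be such that $\mu_i=\partial_t\eta_i+\partial_xq_i$ is a measure. Suppose that $N_i$ bounds both the total variation of $\mu_i$ and $\operatorname{ess\,sup}_t\|\eta_i(t)\|_{L^1}$. Then*

$$\Big|\int_I\Big(\overline{\eta_1q_2-\eta_2q_1}-(\bar\eta_1\bar q_2-\bar\eta_2\bar q_1)\Big)dt\Big|\le2N_1N_2 .$$

*For compactly supported functions on $I\times\mathbb R$, the same hypotheses give $|\iint(\eta_1q_2-\eta_2q_1)|\le2N_1N_2$.*

*Proof.* Mollification preserves the bounds $N_i$ on compact subintervals, so we may assume smoothness. Let

$$J(t)=\iint G(x-y)\eta_1(t,x)\eta_2(t,y)\,dx\,dy .$$

Then $|J|\le N_1N_2/2$. Integration by parts shows that $J'$ equals minus the integrand in the statement, plus

$$\iint G(x-y)\big(\mu_1(x)\eta_2(y)+\eta_1(x)\mu_2(y)\big)\,dx\,dy .$$

The time integral of this last term is at most $N_1N_2$ in absolute value. On the line, use $G=\frac12\operatorname{sgn}$. ∎

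For $0<\delta\le1$, a **$\delta$-solution** is an entropy solution on $(0,\infty)\times\mathbb T$ with

$$|u|+r\le1,\qquad |S|\le\delta,\qquad 0<M=\bar\rho\le\delta,\qquad \bar m=0 .$$

Forward time translates of a $\delta$-solution are $\delta$-solutions. Note that $|\xi|\le1$.

For convex $\psi$, the difference of the two sides of (2) is a nonnegative measure. Testing it with functions of $t$ gives

$$|\partial_t\eta_\psi+\partial_xq_\psi|(I\times\mathbb T)\le\operatorname*{ess\,osc}_I\bar\eta_\psi+2\delta|I|M\max_{[-1,1]}|\psi'| . \tag{4}$$

## 4. Loss of energy

The first lemma bounds the total contribution of all densities above a threshold, uniformly in the threshold.

**Lemma 6.** *Let $0<h\le1/2$ and $\tau=h^{-5}$. If $\delta$ is small enough in terms of $h$ and $\gamma$, every $\delta$-solution satisfies*

$$Y:=\int_0^\tau\overline{\rho^2\min(1,r^2/h^2)}\,dt\le C\tau M^2,$$

*with $C$ independent of $h$.*

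*Proof.* Assume $\delta\tau\le1$. For $k>0$, apply Lemma 5 to the entropy pairs generated by $\cos k\xi$ and $\sin k\xi$. Both functions become convex after adding $k^2\xi^2/2$. By (4), we may therefore take $N_i=C(1+k)^2M$.

Multiply the resulting inequality by $e^{-hk}$ and integrate in $k$, using

$$\int_0^\infty e^{-hk}\sin(kz)\,dk=K(z):=\frac z{z^2+h^2}.$$

Let primes denote values at a second point $x'$, with an independent copy $s'$ of $s$. Put

$$\mathcal B(x,x')=\rho\rho'\,\mathsf E[v'K(\xi'-\xi)].$$

We obtain

$$\int_0^\tau\!\!\int\mathcal B(x,x)\,dx\,dt\le\int_0^\tau\!\!\iint\mathcal B(x,x')\,dx\,dx'\,dt+Ch^{-5}M^2 . \tag{5}$$

Since $K$ is odd, symmetrizing in $s,s'$ gives

$$\mathcal B(x,x)=\frac\theta2\rho^2\,\mathsf E\frac{r^2(s'-s)^2}{r^2(s'-s)^2+h^2}\ge c\rho^2\min(1,r^2/h^2).$$

On the right of (5), symmetrize in $(x,s)$ and $(x',s')$. We have

$$v'-v=\xi'-\xi+(\theta-1)(r's'-rs),\qquad zK(z)\le1,\qquad |K|\le\frac1{2h}.$$

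Hence

$$\iint\mathcal B\,dx\,dx'\le\tfrac12M^2+Ch^{-1}M\,\overline{\rho r}.$$

Distinguishing $r\le h$ from $h<r\le1$ gives

$$\rho r\le h\rho+h^{-1/\theta}\rho^2\min(1,r^2/h^2).$$

Thus $Y\le C\tau M^2+C\delta h^{-1-1/\theta}Y$. For small $\delta$, the last term is absorbed on the left. ∎

The next lemma shows that high densities must be accompanied by intermediate ones.

**Lemma 7.** *For every $\delta$-solution, every $\tau>2$ and every $\Lambda>10M$,*

$$\int_1^{\tau-1}\overline{\rho p\,\mathbf 1_{\rho>\Lambda}}\,dt\le C\Lambda\int_0^\tau\overline{\rho\,\mathbf 1_{\rho>\Lambda/2}}\,dt .$$

*Proof.* Lift the solution periodically to $x\in\mathbb R$. Let $Q_\ell$ be a space-time square of half-side $\ell$, and write $\langle\rho\rangle_Q$ for the average of $\rho$ over $Q$.

Suppose that $\ell\le1$ and that the concentric square $Q_{2\ell}$ lies in $t>0$. Choose $\phi\in C_c^\infty(Q_{2\ell};[0,1])$ equal to $1$ on $Q_\ell$, with $|\nabla\phi|\le C/\ell$.

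The space-time divergences of $\phi\,(\rho,m)$ and $\phi\,(m,\rho u^2+p)$ are bounded by $C\ell^{-1}\rho\mathbf 1_{Q_{2\ell}}$. Integrating the first divergence gives

$$\|\phi m(t)\|_{L^1}\le\|\phi\rho(t)\|_{L^1}\le C\ell^{-1}\int_{Q_{2\ell}}\rho .$$

Since $\rho(\rho u^2+p)-m^2=\rho p$, Lemma 5 on the line yields

$$\int_{Q_\ell}\rho p\le C|Q_\ell|\,\langle\rho\rangle_{Q_{2\ell}}^2 . \tag{6}$$

Let $P\in(1,\tau-1)\times(0,1)$ be a Lebesgue point with $\rho(P)>\Lambda$. For squares centered at $P$ with $1/10\le\ell\le1$,

$$\langle\rho\rangle_{Q_\ell}\le M/\ell<\Lambda .$$

There is therefore a largest $\ell<1/10$ with $\langle\rho\rangle_{Q_\ell}=\Lambda$. For this $\ell$ we have $\langle\rho\rangle_{Q_{10\ell}}\le\Lambda$.

By Vitali's lemma, a countable disjoint family $Q^j$ of these squares has fivefold enlargements covering all such $P$. By (6), the left side of the lemma is at most $C\Lambda^2\sum_j|Q^j|$. Finally, $\langle\rho\rangle_{Q^j}=\Lambda$ implies

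$$\Lambda|Q^j|\le2\int_{Q^j}\rho\,\mathbf 1_{\rho>\Lambda/2}.$$

Sum over $j$, using $Q^j\subset(0,\tau)\times(-1,2)$. ∎

**Proposition 8.** *For every $\alpha>0$ there are $\delta_1,\tau_1>0$, depending only on $\alpha$ and $\gamma$, such that every $\delta_1$-solution satisfies $\bar e(t)\le\alpha M$ for a.e. $t>\tau_1$.*

*Proof.* Take $h,\tau,\delta,Y$ as in Lemma 6. Put $\Lambda_0=h^{1/\theta}$, assume also $\delta<\Lambda_0/5$, and set

$$Z=\int_1^{\tau-1}\overline{\rho p}\,dt .$$

Let $2\Lambda_0\le\Lambda\le2\sqrt{\Lambda_0}$. Where $\rho\le\Lambda$, we have $r^2\le4^\theta h$, and hence

$$r^2\le4^\theta h\min(1,r^2/h^2).$$

Lemma 7 therefore gives

$$Z\le ChY+C\Lambda\int_0^\tau\overline{\rho\,\mathbf 1_{\rho>\Lambda/2}}\,dt .$$

Average over this range of $\Lambda$ with respect to $d\Lambda/\Lambda$. The range has measure $(2\theta)^{-1}\log(1/h)$, and

$$\int_{2\Lambda_0}^\infty\rho\,\mathbf 1_{\rho>\Lambda/2}\,d\Lambda\le2\rho^2\mathbf 1_{r>h}.$$

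Consequently,

$$Z\le C\Big(h+\frac1{\log(1/h)}\Big)Y\le\frac{C\tau M^2}{\log(1/h)} . \tag{7}$$

Now apply Lemma 5 to mass and momentum on $(1,\tau-1)$, with $N_1=N_2=M$. Because $\bar m=0$,

$$M\int_1^{\tau-1}\overline{\rho u^2+p}\,dt\le Z+2M^2 .$$

Since $e\le C(\rho u^2+p)$, (7) shows that the average of $\bar e$ over $(1,\tau-1)$ is at most $CM/\log(1/h)$. By (2), $\frac d{dt}\bar e\le2\delta M$. Thus

$$\bar e(t)\le\Big(\frac C{\log(1/h)}+2\delta\tau\Big)M\quad\text{for a.e. }t\in(\tau,\tau+1).$$

Choose $h$ small, and then $\delta$ small. Time translation extends the estimate to a.e. $t>\tau$. ∎

## 5. Loss of amplitude

Put $\vartheta=\min(\theta,1)$ and $\Theta=1-\vartheta/4<1$.

**Proposition 9.** *There are $\alpha,\delta_2,\tau_2>0$, depending only on $\gamma$, such that every $\delta_2$-solution with $\bar e\le\alpha M$ a.e. satisfies $|u|+r\le\Theta$ a.e. for $t>\tau_2$.*

*Proof.* By the reflection $(x,u,S)\mapsto(-x,-u,-S)$, it suffices to bound $w=u+r$.

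*Step 1: choice of constants.* Put $w_0=1-\vartheta/2$ and

$$\Sigma=\{(u,r):\ r\ge0,\ |u|+r\le1,\ u+r\ge w_0\}.$$

On $\Sigma$ we have $u\ge-\vartheta/4$, so

$$u+\theta r\ge\vartheta(u+r)+(1-\vartheta)u\ge\vartheta/4 . \tag{8}$$

Since $0<\sigma<1$ and the compact set $\Sigma$ avoids the origin, we can fix $0<d\le\vartheta/16$ with

$$u^2+\sigma r^2-2\sigma|u|r\ge2d\quad\text{on }\Sigma. \tag{9}$$

Define

$$\zeta=M^{-1}\eta_{\xi^2-d},\qquad j=M^{-1}q_{\xi^2-d},\qquad \mu=\zeta_t+j_x .$$

The hypotheses $\bar e\le\alpha M$ and $\bar m=0$ give

$$\bar\zeta\le\alpha-d,\qquad |\bar j|\le C_0\alpha,\qquad \|\zeta(t)\|_{L^1}\le\alpha+d,$$

where $C_0=\max(1,\theta)$. Put $c_0=\vartheta d/32$, and choose $0<\alpha\le d$ such that

$$\tfrac\vartheta8(d-\alpha)-C_0\alpha\ge2c_0 .$$

Finally, set $\tau_2=1/c_0$, $I=(0,\tau_2+1)$ and $\delta_2=\min(c_0,\alpha/(4|I|))$. By (4) for $\psi=\xi^2$, we have $|\mu|(I\times\mathbb T)\le2\alpha$.

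*Step 2: a pointwise inequality.* Let $\eta_k=\rho\,\mathsf Ee^{k\xi}$. Its flux is $v_k\eta_k$, where

$$v_k=u+\theta r\,\omega(kr),\qquad \omega(y)=\frac{\mathsf E[se^{ys}]}{\mathsf Ee^{ys}} .$$

The function $\omega$ increases from $0$ to $1$ on $[0,\infty)$, and $\omega'(0)=\sigma>0$. For every $\epsilon>0$ it follows that $(1-\omega(y))/\omega(y)\le\epsilon+C_\epsilon/y$. Hence

$$\sup_{0<r\le1}\frac{r(1-\omega(kr))}{\omega(kr)}\longrightarrow0\quad\text{as }k\to\infty .$$

Write $\omega=\omega(kr)$. For all large $k$ we have $r(1-\omega)\le d\,\omega$ and, by (8), $v_k\ge\vartheta/8$ on $\Sigma$. Using (9) and $2\sigma|u|\le1$, we find on $\Sigma$ that

$$\begin{aligned}M(v_k\zeta-j)&=\theta\rho r\big[\omega(u^2+\sigma r^2-d)-2\sigma ur\big]\\&\ge\theta\rho r\big[\omega d-2\sigma|u|r(1-\omega)\big]\ge0 .\end{aligned}$$

Therefore

$$\Gamma:=v_k(\zeta-\bar\zeta)-(j-\bar j)\ge2c_0$$

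wherever the state lies in $\Sigma$. Elsewhere $\eta_k\le\rho e^{kw_0}$, and everywhere $|\Gamma|\le C/M$. Thus

$$\eta_k(2c_0-\Gamma)\le CM^{-1}\rho\,e^{kw_0}\quad\text{a.e.} \tag{10}$$

*Step 3: a weighted entropy.* Let $\Psi=G*\zeta$, with convolution in $x$. Then

$$|\Psi|\le d,\qquad \Psi_x=\zeta-\bar\zeta,\qquad \Psi_t=G*\mu-(j-\bar j).$$

Put

$$H(t)=\int\eta_ke^{-k\Psi}dx\le e^{k(1+d)},\qquad \nu(t)=\frac12\int|\mu|\,dx .$$

Then $\int_I\nu\le d$. By (2),

$$\partial_t\eta_k+\partial_x(v_k\eta_k)\le k\delta_2\eta_k .$$

For smooth quantities, integration by parts and (10) give

$$H'\le k(\delta_2+\nu)H-k\int\eta_k\Gamma e^{-k\Psi}dx\le k(\nu-c_0)H+Cke^{k(w_0+d)} . \tag{11}$$

Gronwall's lemma yields

$$H(t)\le e^{kd}\Big(e^{k(1+d-c_0t)}+Ce^{k(w_0+d)}\Big)\quad\text{for a.e. }t\in I. \tag{12}$$

To justify (12) in general, fix $k$ and mollify $\zeta,j,\mu,\eta_k$ and $v_k\eta_k$ in $(t,x)$. All the linear relations and norm bounds used above are preserved. The remaining expression,

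$$\eta_k\Gamma=(v_k\eta_k)(\zeta-\bar\zeta)-\eta_k(j-\bar j),$$

is bilinear in bounded functions. The same expression in their mollifications therefore converges to it in $L^1$. So (11) holds for the mollified quantities with an additive error tending to zero in $L^1(dt)$. Apply Gronwall's lemma and then remove the mollification to obtain (12).

For a.e. $t\in(\tau_2,\tau_2+1)$ and all large integers $k$, (12) gives

$$\int\rho\,\mathsf Ee^{k(u+rs)}dx\le Ce^{k(w_0+3d)} .$$

Let $k\to\infty$. Since the law of $s$ charges every neighborhood of $1$, we get $u+r\le w_0+3d\le\Theta$ a.e. on $\{\rho>0\}$. The bound is trivial on the vacuum. Time translation completes the proof. ∎

## 6. Proof of Theorem 2

Propositions 8 and 9 give $\delta_*,\tau_*>0$, depending only on $\gamma$, such that every $\delta_*$-solution satisfies $|u|+r\le\Theta$ for $t>\tau_*$.

We may assume $M>0$. Let $V(t)$ be the essential supremum of $|u|+r$ on $(t,\infty)\times\mathbb T$, and put

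$$R_*=\max\big\{(M/\delta_*)^\theta,\ \sqrt{2A/\delta_*},\ 2B/\delta_*\big\}.$$

Suppose that $R\ge R_*$ and $V(t_0)\le R$. Then

$$\big(R^{-1/\theta}\rho,\ R^{-1}u\big)(t_0+t/R,x)$$

is an entropy solution with force $R^{-2}S(t_0+t/R,x)$. It is a $\delta_*$-solution, so

$$V(t_0+\tau_*/R)\le\Theta R . \tag{13}$$

Given $t>0$, take $R=\max\{R_*,\ \tau_*/((1-\Theta)t)\}$. Choose $n$ with $V(0)\le\Theta^{-n}R$. Apply (13) successively at the levels $\Theta^{-n}R,\dots,\Theta^{-1}R$. The total time required is

$$\frac{\tau_*}R\sum_{i=1}^n\Theta^i\le t .$$

Hence $V(t)\le R$, which proves the theorem. ∎

## 7. Proof of Theorem 1

We use the following result of DiPerna, Ding–Chen–Luo, Lions–Perthame–Tadmor and Lions–Perthame–Souganidis. The last two papers together cover all $\gamma>1$.

**Compactness theorem** [5, 6, 10, 11]. *Let $(\rho_n,u_n)$ be uniformly bounded, with $\rho_n\ge0$. Suppose that for every smooth $\psi$, the corresponding sequence $\partial_t\eta_\psi+\partial_xq_\psi$ is precompact in $H^{-1}_{\rm loc}$. Then a subsequence of $(\rho_n,\rho_nu_n)$ converges almost everywhere.*

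Apply Lemma 4 to $(a_\lambda,b_\lambda,f_\lambda)$, drop the tildes, and write $x$ for $y$. We obtain coefficients $g_\lambda,\beta_\lambda$ of period $T_\lambda$, with these properties:

- $T_\lambda>0$ is continuous in $\lambda$;
- $g_\lambda$ and $\beta_\lambda$ depend continuously on $\lambda$ in $L^1_{\rm loc}$;
- $|g_\lambda|\le A$ and $|\beta_\lambda|\le B$ for some constants $A,B$;
- $g_\lambda$ is odd in $x$, and $g_0=\beta_0=0$.

We seek $T_\lambda$-periodic solutions $U=(\rho,m)$ of mass $2M$ that are *symmetric*, meaning that $\rho$ is even and $m$ is odd. The state of rest is $U_*=(2M,0)$. In this section, constants may depend on the data but not on $\varepsilon$ or $\lambda$.

### Step 1. An invariant set

Put $R=C_\gamma((2M)^\theta+\sqrt A+B)+2$ and

$$\mathcal K=\{(\rho,m):\ \rho\ge0,\ |m|+\rho^{1+\theta}\le R\rho\}.$$

This compact convex set consists of the states with $|u|+r\le R$. It contains $U_*$ in its interior.

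Choose $\phi(\rho,u)\in C_c^\infty(\mathbb R^2;[0,1])$, even in $u$. For $\rho\ge0$, require $\phi=1$ where $|u|+r\le R-2$, and $\phi=0$ where $|u|+r\ge R-1$. Let $g^\varepsilon_\lambda,\beta^\varepsilon_\lambda$ be mollifications at scale $\varepsilon$ by a kernel even in each variable. Consider

$$\begin{aligned}\rho_t+m_x&=\varepsilon\rho_{xx},\\ m_t+(\rho u^2+p)_x&=\varepsilon m_{xx}+\rho S^\varepsilon,\qquad S^\varepsilon=\phi(\rho,u)\,(g^\varepsilon_\lambda-\beta^\varepsilon_\lambda u).\end{aligned} \tag{14}$$

The flux and source are Lipschitz functions of $U\in\mathcal K$. Extend them to $\mathbb R^2$ by composing with the nearest-point projection onto $\mathcal K$.

Duhamel's formula then gives a unique global solution for continuous initial data, depending continuously on the data and on $\lambda$. For fixed $\varepsilon$ and bounded data, the solutions are uniformly Hölder continuous on compact subsets of $t>0$, and $U_x\in L^2_{\rm loc}$. They are smooth on any open set where $U\in\mathcal K$ and $\rho>0$. Mass and symmetry are preserved.

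We claim that $\mathcal K$ is invariant. First take data with values in its interior, and choose $R'\in[R-1,R)$ bounding $|u|+r$ initially. Until the solution reaches $\partial\mathcal K$, the function $w=u+r$ satisfies

$$w_t+\Big(u+\theta r-2\varepsilon\frac{\rho_x}\rho\Big)w_x-\varepsilon w_{xx}=S^\varepsilon-\varepsilon\theta(1+\theta)\rho^{\theta-2}\rho_x^2 .$$

Since $S^\varepsilon=0$ where $w\ge R'$, the maximum principle gives $w\le R'$. By reflection, $r-u\le R'$ as well.

The density is a nonnegative solution of $\rho_t+(u\rho)_x=\varepsilon\rho_{xx}$, with bounded drift and positive mass. The parabolic Harnack inequality [1] bounds it below by a positive constant up to any finite exit time. So the solution never reaches $\partial\mathcal K$.

Continuous dependence extends invariance to all $\mathcal K$-valued data. For data of positive mass, Harnack's inequality again gives $\rho>0$ for $t>0$. These solutions are therefore smooth solutions of (14) for $t>0$.

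### Step 2. A branch of viscous periodic solutions

Let $X$ be the set of symmetric maps in $C(\mathbb T;\mathcal K)$ of mass $2M$. It is closed, bounded and convex, and hence an absolute retract.

The time-$T_\lambda$ maps $P_\lambda$ of (14) form a continuous map $[0,1]\times X\to X$ with relatively compact image. Each $P_\lambda$ is compactly homotopic to a constant, so its fixed point index on $X$ is $1$.

Smooth solutions of (14) satisfy

$$\partial_t\eta_\psi+\partial_xq_\psi=\varepsilon\partial_x^2\eta_\psi-\varepsilon D_\psi+S^\varepsilon\eta_{\psi'}, \tag{15}$$

where

$$D_\psi=\rho\,\mathsf E[\psi''(\xi)\xi_x^2]+\theta(1+\theta)\rho^{\theta-1}\rho_x^2\,\mathsf E[s\psi'(\xi)].$$

In particular, $D_\psi\ge0$ for convex $\psi$, and

$$D_{\xi^2}=2\rho u_x^2+2\theta^2\rho^{\gamma-2}\rho_x^2,\qquad |D_\psi|\le\tfrac12\max_{[-R,R]}|\psi''|\;D_{\xi^2}.$$

At $\lambda=0$, integrating (15) over a period shows that every periodic solution has $D_{\xi^2}=0$. Thus $U_*$ is the only fixed point of $P_0$.

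The set $\mathcal F=\{(\lambda,U):P_\lambda U=U\}$ is compact. We claim that its component through $(0,U_*)$ meets $\lambda=1$.

Otherwise, some compact and relatively open subset of $\mathcal F$ contains $(0,U_*)$ and misses $\lambda=1$. Write this subset as $\mathcal F\cap\Omega$, with $\Omega$ open in $[0,1]\times X$. As in [2, Theorem 3.6], excision and generalized homotopy invariance give the contradiction

$$1=\operatorname{ind}_X(P_0,\Omega_0)=\operatorname{ind}_X(P_1,\Omega_1)=0 .$$

Identify each fixed point with its periodic solution. We obtain a compact connected set $\mathcal C_\varepsilon$ in the metric space $[0,1]\times L^1_{\rm loc}(\mathbb R\times\mathbb T)^2$. It contains $(0,U_*)$ and meets $\lambda=1$.

### Step 3. Vanishing viscosity

For solutions in $\mathcal C_\varepsilon$, integrating (15) over one period gives $\varepsilon\iint D_{\xi^2}\le C$. Multiplying the mass equation by $\rho$ then gives

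$$\varepsilon\iint\rho_x^2=-\frac12\iint\rho^2u_x\le C\varepsilon^{-1/2}.$$

Since $|\partial_x\eta_\psi|\le C_\psi(|\rho_x|+\rho|u_x|)$, it follows that $\varepsilon\partial_x\eta_\psi\to0$ in $L^2_{\rm loc}$.

The right side of (15) is thus the sum of a term tending to zero in $H^{-1}_{\rm loc}$ and a term bounded in $L^1_{\rm loc}$. The left side is bounded in $W^{-1,\infty}$. By Murat's lemma [14], these two facts imply precompactness in $H^{-1}_{\rm loc}$.

Consequently, if $\varepsilon_n\to0$, every sequence $(\lambda_n,U_n)\in\mathcal C_{\varepsilon_n}$ has a convergent subsequence. Its limit $(\lambda,U)$ is symmetric and $T_\lambda$-periodic, and has mass $2M$.

Functions of the form $\rho F(\rho,u)$, with $F$ continuous, are continuous on $\mathcal K$, including at the vacuum. We may therefore pass to the limit in (15). This shows that $U$ is an entropy solution with force

$$S=\phi(\rho,u)(g_\lambda-\beta_\lambda u). \tag{16}$$

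It also follows that $\bigcup_n\mathcal C_{1/n}$ is relatively compact. A subsequence of the sets $\mathcal C_{1/n}$ therefore converges in Hausdorff distance to a compact connected set $\mathcal C$. This set contains $(0,U_*)$, meets $\lambda=1$, and consists of periodic entropy solutions with force (16).

### Step 4. Removing the cutoff

Every solution in $\mathcal C$ has zero total momentum and satisfies $|S|\le A+B|u|$. Apply Theorem 2 and use periodicity to let $t\to\infty$. This gives

$$|u|+r\le C_\gamma\big((2M)^\theta+\sqrt A+B\big)=R-2\quad\text{a.e.}$$

Hence $\phi(\rho,u)=1$ almost everywhere, and the force is exactly $g_\lambda-\beta_\lambda u$.

Lemma 4 turns each point of $\mathcal C$ into a $T$-periodic entropy solution of mass $M$ for the data $(a_\lambda,b_\lambda,f_\lambda)$. The changes of coordinates depend continuously on $\lambda$ in $C^1_{\rm loc}$, and the solutions are uniformly bounded. The resulting map from $\mathcal C$ into $[0,1]\times L^1((0,T)\times\mathbb R)^2$ is therefore continuous. Its image is the required compact connected set. ∎
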